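\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\D{\mathcal D}
\def\na{\nabla}
\def\om{\omega}
\def\tr{\operatorname{tr}}

\title{Sharp determinantal Sobolev and Gagliardo--Nirenberg trace inequalities in high dimensions, and the Dvoretzky--Rogers problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Combining mass transportation with an induction on the dimension, we prove Haddad's conjectured dual random simplex inequality, with its equality cases, for every $p>1$ in all sufficiently large dimensions. This is an $L_p$ extension of Petty's conjectured projection inequality. For a single body and $p\geq2$, we prove it in every dimension up to a universal factor. Letting $p\to\infty$, we solve the Dvoretzky--Rogers problem on circumscribed parallelepipeds up to a universal factor. Finally, we obtain sharp affine Sobolev and Gagliardo--Nirenberg trace inequalities in which the energy is a determinant of gradients, and we find all their extremal functions.
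\end{abstract}

\section{Introduction}

Let $n\geq2$, $1<p<\infty$ and $p'=p/(p-1)$. By a \emph{body} we mean a convex body $K\subset\R^n$ with the origin in its interior. We write $|K|$, $g_K$ and $h_K$ for its volume, gauge and support function, and $\om_n$ for the volume of the Euclidean unit ball $B_2^n$.

For $p<n$, $p^*=np/(n-p)$ and symmetric $K$, Cordero-Erausquin, Nazaret and Villani \cite{CNV} proved by mass transportation that
\begin{equation}\label{CNV}
\|h_K(\na f)\|_p\geq S_{n,p}\,(|K|/\om_n)^{1/n}\|f\|_{p^*},
\end{equation}
where $S_{n,p}$ is the Euclidean Sobolev constant. Equality holds exactly for $f=c(\lambda+g_K(x-x_0)^{p'})^{1-n/p}$. There is a counterpart on the half space $\R^n_+=\{(t,x):t\geq0,\ x\in\R^{n-1}\}$. Let
\[
a\geq n>p,\qquad r=\frac{p(a-1)}{a-p},\qquad\theta=\frac{a-p}{p(a-n)+n-p},
\]
and let $M\subset\R^{n-1}$ be a symmetric body of volume $\om_{n-1}$. The sharp Gagliardo--Nirenberg trace inequality of Bolley et al.\ \cite{BCFGG} gives
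\begin{equation}\label{GN}
\|f\|_{L^r(\partial\R^n_+)}\leq D_{n,p,a}\big(\|\partial_tf\|_p^p+\|h_M(\na_xf)\|_p^p\big)^{\theta/p}\|f\|_r^{1-\theta}.
\end{equation}
Nguyen \cite{Ng} showed that its extremals are exactly the functions
\[
c\big((\lambda+t)^{p'}+g_M(x-x_0)^{p'}\big)^{1-a/p},\qquad \lambda>0.
\]
Evaluating on them shows that $D_{n,p,a}$ does not depend on $M$.

Affine Sobolev and trace inequalities arise when the body is adapted to the function. The known ones \cite{LYZ02,DHJM,Ng} rest on the $L_p$ Petty projection inequality or on the $L_p$ Busemann--Petty centroid inequality. Haddad \cite{Had} proposed a different affine energy, namely the determinant of $n$ gradients taken at independent points. Let $S_p(K,\cdot)=h_K^{1-p}S(K,\cdot)$ be the $L_p$ surface area measure, and put
\[
I_p(K_1,\dots,K_n)=\int|\det(u_1,\dots,u_n)|^p\,dS_p(K_1,u_1)\cdots dS_p(K_n,u_n).
\]
Let $\Delta_{n,p}$ be the $L^p$ norm of the determinant of $n$ independent uniform unit vectors, so that
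\[
\Delta_{n,p}^p=\prod_{j=1}^n\frac{\Gamma(\frac{j+p}2)\Gamma(\frac n2)}{\Gamma(\frac j2)\Gamma(\frac{n+p}2)}.
\]
Haddad's conjecture is that, for $1\leq p<n$,
\begin{equation}\label{Had}
I_p(K_1,\dots,K_n)\geq n^n\om_n^p\,\Delta_{n,p}^p\prod_{i=1}^n|K_i|^{\frac{n-p}n}.
\end{equation}
For $p=1$ this is equivalent to Petty's conjecture on the volume of the projection body. That conjecture was settled in 2026, for $n=3$ by Chen, Feng, Li, Xi and Xu and for $n\geq4$ by OpenAI; see \cite{OAI} for both. The proof in \cite{OAI} uses a reduction to a bilinear inequality, which is possible because $I_1$ is a mixed volume. The case $p=2$ is a statement about mixed discriminants. For other $p$, Haddad proved a weaker inequality involving the $p$-affine surface area, which is void for polytopes. To our knowledge, \eqref{Had} was not known in any dimension for any $p\neq1,2$. Our main results are the following.

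\begin{theorem}\label{T1}
For every $p>1$ there is $n_0(p)$, bounded on compact subsets of $(1,\infty)$, such that \eqref{Had} holds for all $n\geq n_0(p)$ and all bodies $K_1,\dots,K_n\subset\R^n$. Equality holds if and only if the $K_i$ are dilates of one origin-centered ellipsoid.
\end{theorem}

\begin{theorem}\label{T2}
There is a universal constant $c_*>0$ such that, for all $n\geq2$, all $p\geq2$ and all bodies $K\subset\R^n$,
\begin{equation}\label{approx}
I_p(K,\dots,K)^{1/p}\geq c_*\big(n^n\om_n^p\,\Delta_{n,p}^p|K|^{n-p}\big)^{1/p}.
\end{equation}
Consequently, every symmetric body $K\subset\R^n$ is contained in a parallelepiped $P$ with
\begin{equation}\label{DR}
|P|\leq\frac1{c_*}\,\frac{2^n}{\om_n}\,|K|.
\end{equation}
\end{theorem}

The ball shows that \eqref{DR} is optimal up to the value of $c_*$. The problem of the smallest circumscribed parallelepiped goes back to Dvoretzky and Rogers \cite{DR}, who obtained \eqref{DR} with $(n^n/n!)^{1/2}$ in place of $1/c_*$. Pe\l czy\'nski and Szarek \cite{PS} improved this slightly, and showed the limitation of the method based on John's ellipsoid. All earlier bounds known to us lose a factor $\exp((\frac12+o(1))n)$. One cannot take $c_*=1$ for all $n$, as the regular hexagon shows.

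Our proof does not give \eqref{Had} with the exact constant in small dimensions, and we have not made $n_0(p)$ explicit.

The proof has two parts. A Brenier map first replaces the normal vectors of a body by a vector field on the sphere whose linear part has a large determinant. We then show that in high dimension the $L^p$ norm of a random determinant can only decrease when each column is replaced by its linear part (Proposition \ref{main}). This is proved by removing one column at a time. We carry along a penalty for nonlinearity, and the gain at each step eventually cancels it. The use of the Brenier map follows \cite{CNV}. The idea of passing to a field over the uniform sphere and testing against the kernel of the ball comes from \cite{OAI}. Successive projections appear in \cite{DR}, and the position used below is that of Lewis \cite{Lew}.

We recall the tools we need. Given probability densities $F,G$ on $\R^n$, there is a convex function $\varphi$ whose gradient pushes $F\,dx$ to $G\,dx$. It satisfies $F=G(\na\varphi)\det D_A^2\varphi$ almost everywhere on $\{F>0\}$, where $D^2_A\varphi$ is the absolutely continuous part of the Hessian \cite{Bre,McC}. For $1<q\leq2$ and functions with values in a Hilbert space, we have \cite{BCL}
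\begin{equation}\label{BCL}
\Big\|\frac{f+g}2\Big\|_q^2+(q-1)\Big\|\frac{f-g}2\Big\|_q^2\leq\frac{\|f\|_q^2+\|g\|_q^2}2.
\end{equation}
Finally, let $Y$ be a polynomial of degree at most $d$ with values in a Hilbert space. For the uniform probability on a sphere of any dimension, hypercontractivity \cite{Bec} gives
\begin{equation}\label{hyper}
\|Y\|_m\leq C(m,d)\|Y\|_2,\qquad 2\leq m<\infty.
\end{equation}

We turn to the functional inequalities. The first is the Sobolev inequality corresponding to \eqref{Had}. Let $\dot W^{1,p}$ denote the space of $f\in L^{p^*}(\R^n)$ with $\na f\in L^p$.

\begin{theorem}\label{T3}
Let $1<p<n$ and $n\geq n_0(p)$. For nonzero $f_1,\dots,f_n\in\dot W^{1,p}$,
\begin{equation}\label{Sob}
\Big(\int_{(\R^n)^n}|\det(\na f_1(x_1),\dots,\na f_n(x_n))|^p\,dx_1\cdots dx_n\Big)^{1/p}\geq\Delta_{n,p}S_{n,p}^n\prod_{i=1}^n\|f_i\|_{p^*}.
\end{equation}
Equality holds if and only if $f_i=c_i(\lambda_i+|T(x-y_i)|^{p'})^{1-n/p}$, with $c_i\neq0$, $\lambda_i>0$, $y_i\in\R^n$ and one matrix $T\in{\rm GL}_n$. If $f_1=\dots=f_n$, then \eqref{Sob} holds for all $2\leq p<n$ after multiplying its right-hand side by $c_*$.
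\end{theorem}

For a function on the half space, define $\mathcal G_p(f)\geq0$ by
\[
\mathcal G_p(f)^{(n-1)p}=\Delta_{n-1,p}^{-p}\int_{(\R^n_+)^{n-1}}|\det(\na_xf(z_1),\dots,\na_xf(z_{n-1}))|^p\,dz_1\cdots dz_{n-1}.
\]

\begin{theorem}\label{T4}
Let $a\geq n>p>1$ and $n-1\geq n_0(p)$. For $f\in L^r(\R^n_+)$ with $\na f\in L^p(\R^n_+)$,
\begin{equation}\label{trace}
\|f\|_{L^r(\partial\R^n_+)}\leq D_{n,p,a}\Big(\mathcal G_p(f)^p+\min_{y\in\R^{n-1}}\|\partial_tf+y\cdot\na_xf\|_p^p\Big)^{\theta/p}\|f\|_r^{1-\theta}.
\end{equation}
Equality holds if and only if
\[
f(t,x)=c\big((\lambda+t)^{p'}+|T(x-x_0-ty)|^{p'}\big)^{1-a/p}
\]
with $c\in\R$, $\lambda>0$, $x_0,y\in\R^{n-1}$ and $|\det T|=1$.
\end{theorem}

Section 2 contains the proof of Theorem \ref{T1}. In Section 3 we modify the induction so that it is uniform in $p$, and prove Theorem \ref{T2}. Theorems \ref{T3} and \ref{T4} are deduced in Section 4.

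\section{Proof of Theorem \ref{T1}}

In this section $c,C$ are positive constants which, unless otherwise stated, depend only on $p$, locally uniformly in $(1,\infty)$. The Euclidean norm of a vector, matrix or tensor is denoted by $|\cdot|$. We let $s,s_1,s_2,\dots$ be independent points with the uniform law $\sigma$ on $S^{k-1}$.

A \emph{field} is a map $\xi\in L^p(\sigma;\R^k)$. Put
\[
A(\xi)=k\,\E[\xi(s)s^T],\qquad \D(\xi_1,\dots,\xi_k)=\Delta_{k,p}^{-1}\,\|\det(\xi_1(s_1),\dots,\xi_k(s_k))\|_p.
\]
Thus $s\mapsto A(\xi)s$ is the linear part of $\xi$. For random vectors we write $\eta\preceq\xi$ if $\|\eta\cdot y\|_p\leq\|\xi\cdot y\|_p$ for all $y$. A determinant is linear in each column, so replacing an independent column $\xi$ by some $\eta\preceq\xi$ cannot increase its $L^p$ norm. Our aim is the following inequality.

\begin{proposition}\label{main}
If $k\geq n_0(p)$, then all fields satisfy
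\[
\D(\xi_1,\dots,\xi_k)\geq\prod_{i=1}^k|\det A(\xi_i)|^{1/k}.
\]
If both sides are equal and positive, the ellipsoids $A(\xi_i)B_2^k$ are dilates of each other.
\end{proposition}

We first explain why this suffices. Let $X_K=\na g_K(x)$, where $x$ is uniform in $K$. For $p$-homogeneous $\phi$ we have $\E\phi(X_K)=\frac1{n|K|}\int\phi\,dS_p(K)$. So, with independent columns, \eqref{Had} reads
\begin{equation}\label{Had2}
\|\det(X_{K_1},\dots,X_{K_n})\|_p\geq\Delta_{n,p}\prod_{i=1}^n(\om_n/|K_i|)^{1/n}.
\end{equation}

\begin{lemma}\label{transport}
For every body $K\subset\R^n$ there is a field $\xi\preceq X_K$ such that $A(\xi)$ is positive definite and $\det A(\xi)\geq\om_n/|K|$. If equality holds, then $K=A(\xi)^{-1}B_2^n$.
\end{lemma}

\begin{proof}
Let $V=g_K^{p'}/p'$, and let $x$ have density $F$ proportional to $\exp(-V)$. Then $\E g_K(x)^{p'}=n$. Moreover, $\na g_K(x)$ is independent of $g_K(x)$ and has the law of $X_K$.

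Let $\na\varphi$ be the Brenier map from $F$ to the density proportional to $\exp(-|y|^{p'}/p')$. The direction $s=\na\varphi/|\na\varphi|$ is uniform and independent of $|\na\varphi|$, and $\E|\na\varphi|^{p'}=n$. Define
\[
\xi(s)=\frac1n\,\E\big[\,|\na\varphi|\,\na V\,\big|\,s\big].
\]
The conditional H\"older inequality gives $\|\xi\cdot y\|_p\leq n^{-1/p}\|\na V\cdot y\|_p=\|X_K\cdot y\|_p$.

Since $\na V\in L^p(F)$ and $\na\varphi\in L^{p'}(F)$, we may integrate by parts with a cutoff and get
\[
A(\xi)=\E[\na V\,\na\varphi^T]=\int F\,d(D^2\varphi)\geq\E D_A^2\varphi.
\]
The Monge--Amp\`ere equation gives $\E\log\det D_A^2\varphi=\log(\om_n/|K|)$, and the inequality follows from the concavity of $\log\det$. Equality forces $D^2\varphi$ to be the constant matrix $A(\xi)$. Then $\na\varphi$ is affine, and comparison of the two densities gives $g_K(x)=|A(\xi)x|$.
\end{proof}

Lemma \ref{transport} and Proposition \ref{main} give \eqref{Had2} and the necessity of the equality condition. The sufficiency follows from linear invariance. It remains to prove the proposition.

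\medskip
\noindent\textbf{Removing one column.} For a unit vector $u$, let $P_u$ be the orthogonal projection onto $u^\perp$. Write $s=\tau s'+tu$, where $t=s\cdot u$ and $\tau=\sqrt{1-t^2}$. Then $s'$ is uniform on the unit sphere of $u^\perp$ and independent of $t$. For $b\in\{2,p\}$, set
\[
R^b_u\xi(s')=\frac{\E_t[\xi(\tau s'+tu)\,\tau^{b-1}]}{\E\tau^b},\qquad\kappa_b=\frac{\E\tau^b}{\|\tau\|_p\|\tau^{b-1}\|_{p'}}.
\]
Note that $R^b_us=s'$, that $\kappa_p=1$, and that $\kappa_2\geq1-1/k$. H\"older's inequality in $t$ gives $\kappa_b\|\tau\|_p\,R^b_u\xi\preceq\xi$. Also $\Delta_{k,p}=\|\tau\|_p^{k-1}\Delta_{k-1,p}$. Define
\[
G(x)=\Delta_{k,p}^{-1}\|\det(x,\xi_2(s_2),\dots,\xi_k(s_k))\|_p,
\]
so that $\D(\xi_1,\dots,\xi_k)=\|G(\xi_1)\|_p$. For all unit vectors $u,u_2,\dots,u_k$ and all $b_i\in\{2,p\}$ we obtain
\begin{equation}\label{step}
G(u)\geq\D\big(\kappa_{b_2}P_uR^{b_2}_{u_2}\xi_2,\dots,\kappa_{b_k}P_uR^{b_k}_{u_k}\xi_k\big).
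\end{equation}
On the right, the hyperplanes are identified with $\R^{k-1}$ by isometries.

Suppose that $\xi=s+e$ with $A(e)=0$. The linear part of $R^2_u\xi$ is the inclusion of $u^\perp$ in $\R^k$. The linear part of $R^p_u\xi$ is the restriction to $u^\perp$ of $I+N(u)$, where
\begin{equation}\label{N}
N(u)=\frac{k-1}{\E\tau^p}\,\E\big[e(s)s^T\tau^{p-2}\big].
\end{equation}
(We use $N$ only when $e=0$, $p\geq2$ or $k$ is large.) Put $B(u)=P_uN(u)P_u$. Since $\int\tau^{p-2}P_us\,d\sigma(u)=s\,\E\tau^p$ and $\E[e\cdot s]=0$, we have
\begin{equation}\label{meanzero}
\int\tr B(u)\,d\sigma(u)=0.
\end{equation}

Let $q=\min(p,2)$. For a field with invertible linear part, we measure nonlinearity by
\[
\delta(\xi)=\|A(\xi)^{-1}\xi-s\|_q^2,\qquad\ell(\xi)=\log(1+k\delta(\xi)).
\]
Both quantities are unchanged when $\xi$ is replaced by $T\xi\circ O$, with $T$ invertible and $O$ orthogonal. For $\Theta\geq0$, let $H_k(\Theta)$ be the statement that
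\[
\log\D(\xi_1,\dots,\xi_k)\geq\frac1k\sum_{i=1}^k\big(\log|\det A(\xi_i)|-\Theta\,\ell(\xi_i)\big)
\]
for all fields with invertible linear parts. We want to prove $H_k(0)$.

\begin{lemma}\label{position}
Let $|\det A(\xi)|=1$. There are $T\in{\rm SL}_k$, an orthogonal map $O$ and $\gamma\geq0$ such that $\zeta=\exp(-\gamma)\,T\xi\circ O$ has the following properties. The matrix $A(\zeta)$ is positive definite, and $\lambda=|\zeta|^q\sigma$ is a probability measure. The direction $u=\zeta/|\zeta|$ satisfies $\E_\lambda uu^T=I/k$. Finally,
\[
\|\zeta-s\|_q^2\leq C\gamma,\qquad\ell(\xi)\leq Ck\gamma.
\]
\end{lemma}

\begin{proof}
Choose $T$ to minimize $\|T\xi\|_q$, and call the minimum $\exp\gamma$. The first variation gives $\E_\lambda uu^T=I/k$. Choose $O$ by polar decomposition.

The eigenvalues $a_j$ of $A(\zeta)$ have product $\exp(-k\gamma)$ and mean $\E[\zeta\cdot s]\leq1$. Hence $\gamma\geq0$ and $\E[\zeta\cdot s]\geq\exp(-\gamma)$. It follows that $\|(\zeta+s)/2\|_q\geq\exp(-\gamma/2)$, and \eqref{BCL} gives $\|\zeta-s\|_q^2\leq4\gamma/(q-1)$.

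Put $y=k\gamma$. We have $\sum(a_j-1-\log a_j)\leq y$, and each term is nonnegative. Therefore $a_j\geq\exp(-1-y)$ and $\sum(a_j-1)^2\leq Cy(1+y)^2$. This yields
\[
k\delta(\xi)\leq\frac{2k\|\zeta-s\|_q^2+2\sum(a_j-1)^2}{\min a_j^2}\leq Cy(1+y)^2\exp(2y),
\]
and so $\ell(\xi)\leq Cy$.
\end{proof}

Now take $k$ fields with $|\det A(\xi_i)|=1$. Apply Lemma \ref{position} to $\xi_1$, and apply the same $T$ to the other fields. After composing these with orthogonal maps, we may write, for $i\geq2$,
\[
\xi_i=Q_i^{-1}(s+e_i),\qquad A(e_i)=0,\qquad Q_i>0,\qquad\det Q_i=1.
\]
For a unit vector $u$, put $u_i=Q_iu/|Q_iu|$. Then $P_uQ_i^{-1}=P_uQ_i^{-1}P_{u_i}$, and this map from $u_i^\perp$ to $u^\perp$ has determinant $\pm|Q_iu|$. Set
\[
\eta_i^u=s'+P_{u_i}R^{b_i}_{u_i}e_i.
\]
Its linear part is $I+B_i$. Here $B_i=0$ if $b_i=2$, while for $b_i=p$ it is the matrix $B(u_i)$ formed from $e_i$.

By Jensen's inequality, $\log\D\geq\log\|G(\xi_1)\|_q\geq\gamma+\E_\lambda\log G(u)$. So \eqref{step} and $H_{k-1}(\Theta)$ give
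\begin{equation}\label{recursion}
\log\D\geq\frac1{k-1}\sum_{i=2}^k\Big(\gamma_i+(k-1)\log\kappa_{b_i}+\E_\lambda\big[\log|\det(I+B_i)|-\Theta\,\ell(\eta_i^u)\big]\Big),
\end{equation}
where $\gamma_i=\gamma+\E_\lambda\log|Q_iu|$. The concavity of the logarithm gives
\[
\log|Q_iu|=\log(u^TQ_iu)-\log(u\cdot u_i)\geq u^T(\log Q_i)u+\tfrac12|u_i-u|^2.
\]
Since $\E_\lambda uu^T=I/k$ and $\tr\log Q_i=0$, it follows that
\begin{equation}\label{gain}
\gamma_i\geq\gamma+\tfrac12\E_\lambda|u_i-u|^2.
\end{equation}

The next lemma starts the induction.

\begin{lemma}\label{base}
For each $k$, the statement $H_k(\Theta)$ holds for some finite $\Theta=\Theta(k,p)$, locally bounded in $p$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $k$. Normalize $|\det A(\xi_i)|=1$, and let $\delta=\max\delta(\xi_i)$. In dimension one we have $\D\geq1$.

Run the argument for \eqref{recursion} with all $b_i=2$ and no penalty. Since $\kappa_2^{k-1}\geq1/3$, induction gives $\D\geq3^{-k}$. It is therefore enough to show that $\D\geq1-C\delta$ for small $\delta$.

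We may write $\xi_i=A_i(s+e_i)$, with $A(e_i)=0$, $A_i>0$ and $A_1=I$. Put $d=\max|\log A_i|$ and $\D_0=\D(A_1s,\dots,A_ks)$. Run the same argument on linear fields with all $b_i=p$. The reduced fields are again linear, so induction gives
\[
\log\D_0\geq\frac1{k-1}\sum_{i\geq2}\E\log|A_i^{-1}s|\geq c\min(d,1)^2.
\]
For the last step, note that $X\mapsto\E\log|\exp(X)s|$ is convex along rays of traceless symmetric matrices, and that it equals $|X|^2/(k+2)+O(|X|^3)$ near $0$.

Testing against $|s\cdot y|^{p-2}s\cdot y$ shows that $(1-C\sqrt\delta)s\preceq s+e_i$. So $\D\geq(1-C\sqrt\delta)\D_0$, which settles the case $d\geq1$.

Suppose that $d\leq1$. Test $\det(\xi_i(s_i))$ against $|J|^{p-2}J$, where $J=\det(A_is_i)$, and expand by multilinearity. Terms containing at least two of the $e_i$ are $O(\delta)$. The term containing only $e_i$ is a bounded multiple of $\E[e_i\cdot\na\Phi_i]$, where, by a change of variables,
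\[
\Phi_i(x)=\int|\det(y_1,\dots,y_{i-1},x,y_{i+1},\dots,y_k)|^p\prod_{j\neq i}|A_j^{-1}A_iy_j|^{-k-p}\,d\sigma(y_j).
\]
The product of the densities is $1+O(d)$. Hence $\na\Phi_i(s)$ is a constant multiple of $s$ up to an error $O(d)$. Since $\E[e_i\cdot s]=0$, we conclude that
\[
\D\geq1+cd^2-Cd\sqrt\delta-C\delta\geq1-C\delta.\qedhere
\]
\end{proof}

The following lemma is the main estimate. It says that in high dimension the errors in \eqref{recursion} are smaller than the gain, while the penalty hardly grows.

\begin{lemma}\label{errors}
Let $k\geq k_0(p)$ and $\ell(\xi_1)\geq\ell(\xi_i)$. Then $b_i$ can be chosen so that $I+B_i$ is invertible for all $u$, and
\begin{gather}
(k-1)\log\kappa_{b_i}+\E_\lambda\log\det(I+B_i)\geq-\gamma_i/2,\label{e1}\\
\E_\lambda\,\ell(\eta_i^u)\leq(1+Ck^{-3/2})\,\ell(\xi_i).\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
Write $e=e_i$ and $\delta=\|e\|_q^2$. For fixed $m$ we have $\log\E\tau^m=-m/(2k)+O(k^{-2})$. It follows that $(k-1)\log\kappa_2\geq-C_1/k$. By H\"older's inequality, it also follows that for both values of $b$ and every $u$,
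\begin{equation}\label{growth}
(k-1)\|R_u^be\|_q^2\leq(k-1)\frac{\|\tau^{b-1}\|_{q'}^2}{(\E\tau^b)^2}\,\delta\leq(1+Ck^{-2})\,k\delta.
\end{equation}
We shall use the inequality $\log(1+(1+\epsilon)x)\leq(1+\epsilon)\log(1+x)$ for $x,\epsilon\geq0$.

If $k\gamma_i\geq2C_1$, take $b_i=2$. Then $B_i=0$, and \eqref{e1} and \eqref{e2} are immediate.

Otherwise take $b_i=p$. We have $\ell(\xi_i)\leq\ell(\xi_1)\leq Ck\gamma\leq C$. Together with \eqref{gain}, this gives
\begin{equation}\label{small}
\delta+\|\zeta-s\|_q^2+\E_\lambda|u_i-u|^2\leq C\gamma_i\leq C/k.
\end{equation}
We may assume that $\delta>0$. Write $\tau^{p-2}=1-\frac{p-2}2t^2+\rho_0(t)$, where $|\rho_0|\leq Ct^4\tau^{-1}$ and $|\rho_0'|\leq C|t|^3\tau^{-3}$. As $A(e)=0$, formula \eqref{N} becomes
\[
N(u)=\mathcal T(u,u)+\mathcal R(u).
\]
Here $\mathcal T$ is the four-tensor $\E[e\otimes s\otimes s\otimes s]$ multiplied by a number of size $O(k)$, and $\mathcal R$ is the contribution of $\rho_0$.

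We bound $\mathcal T$ by duality. Since $A(e)=0$, it suffices to pair it with tensors $Q$ that are symmetric and traceless in their last three indices. For these, \eqref{hyper} gives $\|Q(s,s,s)\|_{q'}\leq Ck^{-3/2}|Q|$.

We bound $\mathcal R$ and its derivatives by pairing with a matrix $Q$ and using H\"older's inequality. For fixed $m$ and large $k$, we have $\|Qs\|_m\leq Ck^{-1/2}|Q|$, $\|t\|_m\leq Ck^{-1/2}$ and $\|\tau^{-1}\|_m\leq C$. The results are
\begin{equation}\label{TR}
|\mathcal T|\leq C\sqrt{\delta/k},\qquad\sup|\mathcal R|+{\rm Lip}(\mathcal R)\leq Ck^{-3/2}\sqrt\delta.
\end{equation}
In particular $|B_i|\leq C\sqrt{\delta/k}\leq C/k$. Since $\E_\lambda uu^T=I/k$, we have
\[
\E_\lambda|\mathcal T(u,u)|^2\leq\E_\lambda|\mathcal T(u,\cdot)|^2=|\mathcal T|^2/k.
\]
Using $|\mathcal T(u_i,u_i)-\mathcal T(u,u)|\leq2|\mathcal T||u_i-u|$ and \eqref{small}, we get
\begin{equation}\label{meanB}
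\E_\lambda|B_i|\leq C\sqrt\delta/k.
\end{equation}

Now $\delta(\eta_i^u)$ is the squared $L^q$ norm of $(I+B_i)^{-1}(P_{u_i}R^p_{u_i}e-B_is')$. Hence
\[
\sqrt{\delta(\eta_i^u)}\leq(1+2|B_i|)\Big(\|R^p_{u_i}e\|_q+\frac{|B_i|}{\sqrt{k-1}}\Big).
\]
By \eqref{growth} and $k\delta\leq C$, this gives
\[
(k-1)\delta(\eta_i^u)\leq\Big(1+Ck^{-2}+\frac{C|B_i|}{\sqrt{k\delta}}\Big)k\delta.
\]
Thus \eqref{e2} follows from \eqref{meanB}.

For \eqref{e1}, we start from $\log\det(I+B_i)\geq\tr B_i-|B_i|^2$, where $|B_i|^2\leq C\gamma_i/k$. Write
\[
\tr B(u)=\tr N(u)-u^TN(u)u=u^TWu+\rho(u),
\]
where $W$ is the symmetric matrix with $u^TWu=\tr\mathcal T(u,u)$. By \eqref{TR},
\[
|W|\leq C\sqrt\delta,\qquad\sup|\rho|+{\rm Lip}(\rho)\leq C\sqrt{\delta/k}.
\]
The quadratic form $u^TWu$ has the same mean under $\lambda$ as under $\sigma$. So \eqref{meanzero} gives
\[
|\E_\lambda\tr B(u)|=\Big|\E\Big[|\zeta|^q\rho\Big(\frac\zeta{|\zeta|}\Big)-\rho(s)\Big]\Big|\leq C\sqrt{\delta/k}\;\E\big[(1+|\zeta|)^{q-1}|\zeta-s|\big]\leq Ck^{-1/2}\gamma_i.
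\]
Moreover,
\[
|\tr B(u_i)-\tr B(u)|\leq\big(2|Wu|+C\sqrt{\delta/k}\big)|u_i-u|+|W||u_i-u|^2.
\]
Since $\E_\lambda|Wu|^2=|W|^2/k$, the $\lambda$-mean of the right-hand side is at most $Ck^{-1/2}\gamma_i$, by \eqref{small}. The total error is therefore at most $Ck^{-1/2}\gamma_i$, which is at most $\gamma_i/2$ for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Assume $H_{k-1}(\Theta)$, with $k\geq k_0$. Normalize the fields, and order them so that $\ell(\xi_1)$ is the largest. Let $\bar\ell$ be the mean of all $k$ numbers $\ell(\xi_i)$. The mean of those with $i\geq2$ is at most $\bar\ell$, and $\gamma_i\geq\gamma\geq2c\bar\ell/k$ by Lemma \ref{position}. Hence \eqref{recursion} and Lemma \ref{errors} give
\begin{equation}\label{final}
\log\D\geq\frac1{2(k-1)}\sum_{i\geq2}\gamma_i-(1+Ck^{-3/2})\Theta\bar\ell\geq-\Big((1+Ck^{-3/2})\Theta-\frac ck\Big)\bar\ell.
\end{equation}
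Starting from Lemma \ref{base} at $k_0$, we obtain $H_k(\Theta_k)$ with
\[
\Theta_k=\max\big\{0,\ (1+Ck^{-3/2})\Theta_{k-1}-c/k\big\}.
\]
The product $\prod(1+Ck^{-3/2})$ converges and the series $\sum1/k$ diverges. So $\Theta_k=0$ for all $k\geq n_0-1$, where $n_0=n_0(p)$ is locally bounded.

Let $k\geq n_0$, and suppose that equality holds. Then \eqref{final}, with $\Theta=0$, forces all $\gamma_i$ to vanish. By \eqref{gain} and Lemma \ref{position}, we have $\zeta=s$, and $u_i=u$ almost everywhere. Thus $Q_i=I$ for all $i$. This proves the proposition, and with it Theorem \ref{T1}.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $p\geq2$. In this section all constants are independent of $p$ and $k$. Write $\D(\xi)=\D(\xi,\dots,\xi)$, and let $m_k$ be the infimum of $\D(\xi)/|\det A(\xi)|$ over all fields on $S^{k-1}$ with invertible linear part. By Lemma \ref{transport}, inequality \eqref{approx} follows once we know that $m_k\geq c_*$.

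We have $m_1\geq1$. If $A(\xi)=I$, then \eqref{step} with $b_i=2$ and $u_i=u$ gives
\begin{equation}\label{trivial}
G(x)\geq m_{k-1}|x|/3.
\end{equation}
Since $\|\xi\|_p\geq\E[\xi\cdot s]=1$, it follows that $m_k\geq m_{k-1}/3$. Together with Proposition \ref{main}, this bounds $m_k$ from below, uniformly in $k$, for $p$ in any interval $[2,p_0]$. For larger $p$ the bound follows from the next lemma, because $\sum k^{-3/2}<\infty$.

\begin{lemma}\label{largep}
There are universal constants $p_0,k_1,C$ such that $m_k\geq(1-Ck^{-3/2})m_{k-1}$ for all $p\geq p_0$ and $k\geq k_1$.
\end{lemma}

\begin{proof}
We again remove one column. This time the directions $u_i$ in \eqref{step} are chosen exactly uniform, so that spherical harmonics can be used.

\emph{Step 1: reduction to a gradient field.} Given $\xi$, the set of fields $\eta\preceq\xi$ is convex and weakly compact in $L^p$. We may replace $\xi$ by an element of this set that maximizes $|\det A|$. We then take its odd part and apply a linear map. So we may assume that $\xi$ is odd, that $A(\xi)=I$, and that $|\det A(\eta)|\leq1$ for all $\eta\preceq\xi$. Write
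\[
\xi=s+e,\qquad e=ws+v,\qquad v\perp s.
\]
Then $w$ is even and has mean zero.

Let $\phi_\epsilon$ be the flow of a smooth tangent vector field $Z$, with Jacobian $J_\epsilon$. The fields defined by $\xi_\epsilon\circ\phi_\epsilon=J_\epsilon^{-1/p}\xi$ satisfy $\xi_\epsilon\preceq\xi$, and
\[
A(\xi_\epsilon)=k\,\E\big[\xi\,\phi_\epsilon^T\,J_\epsilon^{1/p'}\big].
\]
Differentiating $\log\det A(\xi_\epsilon)$ at $\epsilon=0$ gives $\E[v\cdot Z+\frac1{p'}w\operatorname{div}Z]=0$. In other words, $v=\frac1{p'}\na_Sw$, where $\na_S$ is the spherical gradient.

Expand $w=\sum w_l$ in spherical harmonics. For a traceless symmetric matrix $Q$,
\[
0=\E[e\cdot Qs]=(1+k/p')\,\E[w\,s^TQs].
\]
Hence $w_2=0$, and only even degrees $l\geq4$ occur.

If $\|\xi\|_2\geq3$, then \eqref{trivial} gives $\D(\xi)\geq m_{k-1}$. So we assume that $\|e\|_2^2=\|\xi\|_2^2-1\leq8$. The spectral gap then gives
\begin{equation}\label{wsmall}
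\alpha:=\|w_4\|_2\leq\|w\|_2\leq Ck^{-1/2}.
\end{equation}

\emph{Step 2: estimates for $N$.} By \eqref{N}, $N=\mu\,\mathcal F(es^T)$. Here $\mathcal F$ is the averaging operator with kernel $\tau^{p-2}/\E\tau^{p-2}$, and
\[
\mu=(k-1)\frac{k+p-2}{k+p-3}\leq k.
\]
Up to a constant, $\tau^{p-2}=|P_us|^{p-2}$ is the mean of $|s\cdot y|^{p-2}$ over unit vectors $y\in u^\perp$. So $\mathcal F$ is the spherical Radon transform composed with an $L^2$ contraction that commutes with rotations. Its eigenvalue in even degree $j$ is therefore at most
\[
\pi_j=\frac{1\cdot3\cdots(j-1)}{(k-1)(k+1)\cdots(k+j-3)}
\]
in absolute value. The numbers $\pi_j$ decrease, and $\pi_2\leq Ck^{-1}$, $\pi_4\leq Ck^{-2}$, $\pi_6\leq Ck^{-3}$.

We recall two facts about a spherical harmonic $Y$ of degree $l$, identified with a homogeneous harmonic polynomial. First, $\|\na Y\|_2^2=l(2l+k-2)\|Y\|_2^2$. Second, $Ys$ has components of degrees $l\pm1$ only, the lower one being $\na Y/(2l+k-2)$.

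Split $e=e^0+e^1$ according to $w=w_4+\sum_{l\geq6}w_l$, and split $v$ and $N$ in the same way. The components of $e^1$ have degree at least $5$, and $\|e^1\|_2^2\leq8$. So $e^1s^T$ has degree at least $4$, and its part of degree $4$ has norm at most $Ck^{-1/2}$. Also $\tr N=\mu\mathcal Fw$. Hence
\begin{equation}\label{N1}
\|N^1\|_2+\|\tr N\|_2\leq Ck(\pi_4k^{-1/2}+\pi_6)\leq Ck^{-3/2}.
\end{equation}

Next, $\|e^0\|_2\leq C\sqrt k\,\alpha$, and the part of $e^0$ of degree $3$ is a bounded multiple of $\na w_4$. So $N^0$ is a polynomial of bounded degree, of the form
\[
N^0=O(1/k)\,D^2w_4+N',\qquad\|N'\|_2\leq k\pi_4\|e^0\|_2\leq Ck^{-1/2}\alpha,
\]
where $O(1/k)$ is a scalar. We have $\|D^2w_4\|_2\leq Ck\alpha$ and $D^2w_4(u)u=3\na w_4(u)$. With \eqref{hyper}, this gives
\begin{equation}\label{N0}
\|N^0\|_4\leq C\alpha,\qquad\|(N^0)^Tu\|_4\leq Ck^{-1/2}\alpha.
\end{equation}

Put $\beta=P_uN^Tu$, and split it as $\beta^0+\beta^1$. The expression $\E[\beta\cdot v]$ comes from a rotation-invariant bilinear form in $w$, so different degrees do not interact in it. Using \eqref{wsmall}--\eqref{N0}, we get
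\begin{equation}\label{cross}
|\E[\beta\cdot v]|\leq\|\beta^0\|_2\|v^0\|_2+\|\beta^1\|_2\|v^1\|_2\leq C\alpha^2+Ck^{-3/2}.
\end{equation}
Since $\tr B=\tr N-u^TNu$, we also have $\|\tr B\|_2\leq C/k$.

Finally, put $\nu=|N|+|\tr N|$. Then $\min(\nu,\nu^2)\leq4|N^0|^2+2(|N^1|+|\tr N|)$, so that
\begin{equation}\label{nu}
\|\min(\nu,\nu^2)\|_2\leq C\alpha^2+Ck^{-3/2}.
\end{equation}

\emph{Step 3: conclusion.} Let $Y(u)=G(\xi(u))/m_{k-1}$, so that $\D(\xi)=m_{k-1}\|Y\|_p$. Apply \eqref{step} at the direction of $\xi(u)$, with all $u_i=u$ and all $b_i=p$. In the decomposition $\R^k=\R u\oplus u^\perp$, this gives
\[
Y\geq\left|\det\begin{pmatrix}1+w&\beta^T\\v&I+B\end{pmatrix}\right|.
\]
We claim that
\begin{equation}\label{pointwise}
Y\geq(1+w)(1+\tr B)-\beta\cdot v-C(1+|w|+|v|)\min(\nu,\nu^2).
\end{equation}
If $\nu\leq1/2$, the determinant equals $\det(I+B)\,(1+w-\beta^T(I+B)^{-1}v)$, and we expand it. If $\nu>1/2$, the right-hand side of \eqref{pointwise} is negative for a suitable $C$.

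Let $\Lambda$ be a constant to be fixed, and put $\chi=\Lambda w_4\,1_{\{|\Lambda w_4|\leq1/2\}}$. We have $|\chi-\Lambda w_4|\leq8|\Lambda w_4|^4$, so $\|\chi-\Lambda w_4\|_2\leq C_\Lambda k^{-2}$ by \eqref{hyper} and \eqref{wsmall}. The estimates of Step 2 and \eqref{meanzero} now give
\begin{align*}
\E[(1+\chi)(1+w)]&\geq1+\Lambda\alpha^2-C_\Lambda k^{-2},\\
|\E[(1+\chi)(1+w)\tr B]|&\leq(\|\chi\|_2+2\|w\|_2)\|\tr B\|_2\leq C_\Lambda k^{-3/2},\\
|\E[\chi\,\beta\cdot v]|&\leq(\|\chi\|_4\|\beta^0\|_4+\|\beta^1\|_2)\|v\|_2\leq C_\Lambda k^{-3/2}.
\end{align*}
Multiply \eqref{pointwise} by $1+\chi\in[\frac12,\frac32]$, integrate, and use \eqref{cross} and \eqref{nu}. We find
\[
\E[(1+\chi)Y]\geq1+(\Lambda-C_0)\alpha^2-C_\Lambda k^{-3/2},
\]
where $C_0$ does not depend on $\Lambda$. On the other hand, Taylor's formula gives
\[
\|1+\chi\|_{p'}\leq1+\E\chi+(p'-1)\E\chi^2\leq1+\frac{\Lambda^2\alpha^2}{p-1}+C_\Lambda k^{-2}.
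\]
Choose $\Lambda=2C_0$ and $p_0=2+2\Lambda$. For $p\geq p_0$ we have $\Lambda-C_0\geq\Lambda^2/(p-1)$. H\"older's inequality then gives $\|Y\|_p\geq1-Ck^{-3/2}$.
\end{proof}

This proves \eqref{approx}. Equivalently, for independent copies of $X_K$,
\[
\|\det(X_K,\dots,X_K)\|_p\geq c_*\Delta_{n,p}\,\om_n/|K|.
\]
The vector $X_K$ takes its values in the polar body $K^\circ$, and $\Delta_{n,p}\to1$ as $p\to\infty$. Hence there are $y_1,\dots,y_n\in K^\circ$ with $|\det(y_1,\dots,y_n)|\geq c_*\om_n/|K|$. If $K$ is symmetric, it lies in the parallelepiped $\{x:|x\cdot y_i|\leq1\text{ for all }i\}$, whose volume is $2^n/|\det(y_1,\dots,y_n)|$. This gives \eqref{DR} and completes the proof of Theorem \ref{T2}.

\section{The functional inequalities: proofs of Theorems \ref{T3} and \ref{T4}}

We use the even $L_p$ Minkowski problem in the volume-normalized form of \cite{LYZ04}. It states that every even finite measure on the sphere that is not concentrated on a great subsphere equals $S_p(K,\cdot)/|K|$ for some symmetric body $K$. Consequently, let $X$ be a vector-valued $L^p$ function whose values do not essentially lie in a hyperplane. Then there is a symmetric body $K$ such that
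\begin{equation}\label{Mink}
\int\phi(X)=\E\,\phi(X_K)
\end{equation}
for all even continuous $p$-homogeneous $\phi$. In particular, $\|h_K(X)\|_p=1$.

\begin{proof}[Proof of Theorem \ref{T3}]
A nonzero function in $L^{p^*}$ is not constant along any direction. So \eqref{Mink} associates a body $K_i$ with each $\na f_i$. The left-hand side of \eqref{Sob} equals $\|\det(X_{K_1},\dots,X_{K_n})\|_p$. Moreover, \eqref{CNV} gives
\[
(\om_n/|K_i|)^{1/n}\geq S_{n,p}\|f_i\|_{p^*}.
\]
Thus \eqref{Sob} follows from \eqref{Had2}, and the last assertion of the theorem follows from Theorem \ref{T2}.

If equality holds in \eqref{Sob}, the $K_i$ are dilates of one centered ellipsoid, and each $f_i$ is extremal in \eqref{CNV} for $K_i$. This gives the stated form. Conversely, we may assume that $T=I$. Each $f_i$ is then a radial extremal about $y_i$, and the left-hand side of \eqref{Sob} equals $\Delta_{n,p}\prod\|\na f_i\|_p$.
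\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $f\neq0$, and let $K\subset\R^{n-1}$ be associated with $\na_xf$ by \eqref{Mink}. Let $M$ be the dilate of $K$ of volume $\om_{n-1}$. By \eqref{Had2} in dimension $n-1$,
\begin{equation}\label{compare}
\|h_M(\na_xf)\|_p=(\om_{n-1}/|K|)^{1/(n-1)}\leq\mathcal G_p(f),
\end{equation}
with equality if and only if $M$ is an ellipsoid.

The function $y\mapsto\|\partial_tf+y\cdot\na_xf\|_p$ is convex and coercive, so it has a minimizer $y$. Apply \eqref{GN} to $\tilde f(t,x)=f(t,x+ty)$. This shear preserves the trace, the $L^r$ norm and $\|h_M(\na_xf)\|_p$. With \eqref{compare}, we obtain \eqref{trace}.

If equality holds, then $g_M(x)=|Tx|$ with $|\det T|=1$, and $\tilde f$ is extremal in \eqref{GN}. So $f$ has the stated form. Conversely, both sides of \eqref{trace} are invariant under the changes of variables involved, so we may take $T=I$ and $x_0=y=0$. Then $f$ is radial in $x$, which gives $\mathcal G_p(f)=\|\na_xf\|_p$. By evenness and convexity, the minimum in \eqref{trace} is attained at $0$. Equality now follows from the equality case of \eqref{GN} with $M=B_2^{n-1}$.
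\end{proof}

We close with two remarks. First, applying \eqref{trace} to $f(\lambda t,x)$ and optimizing in $\lambda$ turns the sum into a product, as in \cite{Ng}. The resulting inequality is invariant under all linear maps that preserve $\R^n_+$. For $a=n$ it is a sharp affine Sobolev trace inequality.

Second, for $1<p\leq2$ the new inequalities imply the classical ones. Br\"and\'en and Huh \cite{BH} proved that raising the coefficients of a multiaffine Lorentzian polynomial to a power in $[0,1]$ preserves the Lorentzian property, and that Lorentzian polynomials are log-concave on the positive orthant. Apply this to $\det(\sum_jz_ju_ju_j^T)$ with the power $p/2$. It follows that $\mu\mapsto(\int|\det|^p\,d\mu^{\otimes k})^{1/k}$ is concave on finite measures on $S^{k-1}$. Averaging over rotations shows that $\sigma$ maximizes it among probability measures. Hence the left-hand side of \eqref{Sob} is at most $\Delta_{n,p}\|\na f\|_p^n$ when all $f_i=f$, and $\mathcal G_p(f)\leq\|\na_xf\|_p$. In this range, \eqref{Sob} therefore strengthens the Euclidean Sobolev inequality, and \eqref{trace} strengthens \eqref{GN} with $M=B_2^{n-1}$.

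\end{document}
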